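\documentclass{article}
\usepackage[height=8.6in,width=6.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\half}{\tfrac12}
\newcommand{\frob}[1]{\|#1\|_{\mathrm F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Geodesic concavity and the uniqueness of optimal ellipsoids for log-concave distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest mass that a log-concave distribution gives to a translate of an ellipsoid. We prove that its logarithm is \emph{geodesically concave} in the positive definite matrix that describes the ellipsoid, with no assumption of symmetry or smoothness. It follows that every convex body has exactly one ellipsoid of maximal intersection for each volume between those of its John and L\"owner ellipsoids. We then settle, for all log-concave distributions, the uniqueness problem for three standard robust functionals of location and scatter: the minimum volume ellipsoid, the minimum covariance determinant, and the biweight S-functional. Each is unique unless the density has a sufficiently large flat top, and we give the exact threshold. Outside that case, the concentration iteration for the minimum covariance determinant converges to the global optimum from every starting point.
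\end{abstract}

\section{Introduction}
Two points of the cone $\pp_d$ of real positive definite matrices are joined by the geodesic
\begin{equation}\label{eq.geo}
S_0\#_tS_1=S_0^{1/2}\bigl(S_0^{-1/2}S_1S_0^{-1/2}\bigr)^tS_0^{1/2},\qquad t\in[0,1].
\end{equation}
Sra and Hosseini~\cite{SH} showed how to recognise functions that are convex along these curves (g-convex functions). They used this structure, together with fixed-point iterations, to solve nonconvex problems of scatter estimation globally; see also~\cite{Wie}. In their g-convex models, every observation contributes a g-convex term to the cost.

The estimators that best resist outliers use bounded losses. A bounded g-convex function on $\pp_d$ is constant, so the term-by-term argument cannot reach them. This paper shows that the same geometry applies at the level of the distribution. We integrate against a log-concave density, optimise over the location, and take a logarithm. The resulting function of the scatter matrix is g-concave.

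\subsection*{Motivation}
Given a distribution and a level $\gamma\in(0,1)$, is there only one smallest ellipsoid of mass $\gamma$? This ellipsoid is the \emph{minimum volume ellipsoid} (MVE) functional of Rousseeuw~\cite{Rou}. The same question arises for S-functionals~\cite{Dav,Lop} and for the \emph{minimum covariance determinant} (MCD)~\cite{Rou}. Without uniqueness these estimators have no well-defined target, and their general asymptotic theory takes it as a hypothesis~\cite{Lop,CL}.

Uniqueness was proved for unimodal elliptical distributions by Davies~\cite{Dav} and by Butler, Davies and Jhun~\cite{BDJ}. Tatsuoka and Tyler~\cite{TT} extended it, for the MVE and S-functionals, to affine images of certain densities invariant under permutations and sign changes of the coordinates. They also gave symmetric, strictly unimodal distributions whose MVE is not unique. To our knowledge, all earlier uniqueness theorems for these functionals in dimension $d\ge2$ require symmetry.

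The question also appears in convex geometry. Artstein-Avidan and Katzin~\cite{AK} studied the ellipsoids of given volume that have the largest intersection with a symmetric convex body. They asked whether these are unique, and related the question to the (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey~\cite{CFM}. First-order conditions for bodies without symmetry are given in~\cite{AP}. The work closest to ours is that of Cordero-Erausquin and Rotem~\cite{CR}, who extended the (B)-theorem from the Gaussian to rotationally invariant measures. Their result contains our Theorem~\ref{thm.concave} for \emph{even} densities. Evenness is essential to their proof, which uses a Poincar\'e inequality for odd functions. It is also assumed in recent stability results for the (B)-theorem~\cite{Put}.

We remove the symmetry assumption. We also obtain an explicit modulus of concavity, which yields uniqueness even for discontinuous densities.

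\subsection*{Outline}
Section~\ref{sec.gc} proves g-concavity (Theorem~\ref{thm.concave}). Section~\ref{sec.opt} shows that stationary ellipsoids are globally optimal and determines exactly when the optimum is unique (Theorem~\ref{thm.unique}). Section~\ref{sec.app} applies this to robust estimation and to the fixed-point iteration for the MCD (Theorems~\ref{thm.mve} and~\ref{thm.mcd}).

\section{Geodesic concavity of ellipsoidal mass}\label{sec.gc}
Throughout, $f$ is an upper semicontinuous log-concave probability density on $\R^d$, $P$ is its law, and $K=\{f>0\}$. Such an $f$ is bounded, has moments of all orders, and is continuous off $\partial K$. In particular, slabs of small width have uniformly small probability. Convolution preserves log-concavity~\cite{Pre}. We write $\|\cdot\|$ for the operator norm.

\begin{defn}[Ellipsoidal mass]
Fix an integer $\ell\ge0$. For $z\in\R^d$ and $S\in\pp_d$, let $Q_{z,S}(x)=(x-z)^TS^{-1}(x-z)$ and $E(z,S)=\{Q_{z,S}\le1\}$. Define
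\[
m(z,S)=\int_{E(z,S)}(1-Q_{z,S})^{\ell/2}f\,dx,\qquad \Phi(S)=\log\max_{z}m(z,S).
\]
\end{defn}

The maximum is attained and positive, because $m(\cdot,S)$ is continuous, nonzero, and vanishes at infinity. This function of $z$ is a convolution, so it is log-concave. For $\ell=0$ we have $m=P(E)$. The case $\ell=6$ corresponds to Tukey's biweight, and $\ell=2$ will govern the MCD.

All values of $\ell$ can be treated at once by adding variables. Let $n=d+\ell$, let $B$ be the unit ball of $\R^n$, and write $x=(x',x'')$ with $x'\in\R^d$. We regard $a\in\R^d$ as a vector of $\R^n$, and a symmetric $d\times d$ matrix $A$ as an $n\times n$ matrix, by padding with zeros. Given $(z,S)$, choose $R$ with $RR^T=S$ and put $F(x)=f(z+Rx')$. Integrating out $x''$ gives
\begin{equation}\label{eq.lift}
m\bigl(z+sRa,\;Re^{2sA}R^T\bigr)=\mathrm{const}\cdot N(s),\qquad N(s):=\int_{sa+e^{sA}B}F\,dx,
\end{equation}
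where the constant does not depend on $s$, $a$ or $A$. The curves $s\mapsto Re^{2sA}R^T$ are exactly the geodesics through $S$. If $m(z,S)>0$, we also set
\begin{equation}\label{eq.bC}
d\mu=\frac{F\,dx}{\int_BF}\ \text{ on }B,\qquad d\sigma=\frac{F\,d\mathcal H^{n-1}}{\int_BF}\ \text{ on }\partial B,\qquad b=\int x'\,d\sigma,\qquad C=\int x'x'^T d\sigma .
\end{equation}
Note that $\mu$ is a probability measure, while $\sigma$ need not be.

\subsection{A trace inequality on the ball}
In this subsection $n\ge1$ is arbitrary and $F=e^{-V}$, where $V$ is any smooth convex function on $\R^n$. Put
\[
L=\Delta-\nabla V\cdot\nabla,\qquad \Gamma(u)=\frob{\nabla^2u}^2+\nabla^2V(\nabla u,\nabla u)\ge0 .
\]
We use the divergence theorem, its special case for gradients, and Bochner's identity:
\begin{gather}
\int(\operatorname{div}\xi-\nabla V\cdot\xi)\,d\mu=\int \xi\cdot x\,d\sigma,\label{eq.div}\\
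\int(g\,Lu+\nabla g\cdot\nabla u)\,d\mu=\int g\,(x\cdot\nabla u)\,d\sigma,\label{eq.green}\\
\half L|\nabla u|^2=\nabla u\cdot\nabla Lu+\Gamma(u).\label{eq.boch}
\end{gather}
A Neumann problem for $L$ with smooth, compatible data has a solution that is smooth on the closed ball and unique up to a constant.

The next lemma replaces the inequality for odd functions in~\cite{CR}. Testing Bochner's identity against $1-|x|^2$ is an idea taken from the work of Xia and Xiong~\cite{XX} on Steklov eigenvalues. The second term on the right of~\eqref{eq.trace} is what will give uniqueness.

\begin{lemma}\label{lem.trace}
Let $h$ be smooth on the closed ball with $\int h\,d\sigma=0$, and let $e=\int h\,x\,d\sigma$. Then $|e|^2\le\int h^2d\sigma$, and
\begin{equation}\label{eq.trace}
\int|\nabla h|^2d\mu\ \ge\ \int h^2d\sigma+\half\Bigl(\int h^2d\sigma-|e|^2\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
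Solve $L\varphi=0$ in $B$ with $x\cdot\nabla\varphi=h$ on $\partial B$. Let $\eta=\half(1-|x|^2)$ and $\rho=\int\eta\,\Gamma(\varphi)\,d\mu\ge0$. Since $\eta$ vanishes on $\partial B$, identities \eqref{eq.boch} and \eqref{eq.green} give
\[
\rho=\half\int\eta\,L|\nabla\varphi|^2d\mu=\int x^T\,\nabla^2\varphi\,\nabla\varphi\,d\mu .
\]
Now apply \eqref{eq.green} with $u=\varphi$, taking for $g$ first $x\cdot\nabla\varphi$, then $h$, and then the coordinate functions. We obtain
\begin{equation}\label{eq.three}
\int h^2d\sigma=\int|\nabla\varphi|^2d\mu+\rho,\qquad \int h^2d\sigma=\int\nabla h\cdot\nabla\varphi\,d\mu,\qquad e=\int\nabla\varphi\,d\mu .
\end{equation}
The first and third identities give $|e|^2\le\int h^2d\sigma$. Expanding $\int|\nabla h-\nabla\varphi|^2d\mu\ge0$ with the first two gives
\begin{equation}\label{eq.stek}
\int|\nabla h|^2d\mu\ge\int h^2d\sigma+\rho\ge\int h^2d\sigma .
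\end{equation}

It remains to bound $\rho$ from below. Inequality \eqref{eq.stek} holds in every dimension, so we may use it in $\R^{n+2}$, with $V$ and the test function independent of the last two variables. Under projection to $\R^n$, the surface measure of the sphere becomes $2\pi\,dx$ on $B$, and the volume of the ball becomes $2\pi\eta\,dx$. Therefore
\[
\Var_\mu g\le\int\eta\,|\nabla g|^2d\mu\qquad\text{for every smooth }g.
\]
Summing over $g=\partial_i\varphi$ yields $\int|\nabla\varphi|^2d\mu\le|e|^2+\rho$. By \eqref{eq.three} we get $\int h^2d\sigma\le|e|^2+2\rho$. Substituting this bound on $\rho$ into \eqref{eq.stek} proves \eqref{eq.trace}.
\end{proof}

\subsection{The second variation}
We now differentiate \eqref{eq.lift} twice, following the $L^2$ method of~\cite{CFM,CR}. The Gaussian variance inequality in~\cite{CFM} needs only a vanishing barycentre. Here the condition $b=0$ plays that part, and it holds when the centre is optimal.

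\begin{prop}\label{prop.second}
Let $F=e^{-V}$, with $V$ smooth, convex and independent of $x''$. Then $(\log N)'(0)=a\cdot b+\tr AC$, and the following hold.
\begin{enumerate}
\item[(i)] If $A=0$, $a\neq0$, and the Hessian of $V$ in $x'$ is positive definite, then $(\log N)''(0)<0$.
\item[(ii)] If $b=0$, then $\|C\|\le1$, and for all $a$ and $A$,
\begin{equation}\label{eq.modulus}
(\log N)''(0)\le-\tfrac14\,(1-\|C\|)\,\tr(A^2C).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
We have $N(s)=e^{s\tr A}\int_Be^{-V(sa+e^{sA}x)}dx$. Put $\xi=a+Ax$ and $G=\nabla V\cdot\xi$. The first derivative of $\log N$ is $\tr A-\int G\,d\mu$, which equals $a\cdot b+\tr AC$ by \eqref{eq.div}. The second is
\begin{equation}\label{eq.raw}
(\log N)''(0)=\Var_\mu G-\int\bigl[\nabla^2V(\xi,\xi)+\nabla V\cdot A^2x\bigr]d\mu .
\end{equation}

Solve $Lu=G-\int G\,d\mu$ with $x\cdot\nabla u=0$ on $\partial B$. Differentiating the boundary condition along the tangent vector $\nabla u$ gives $\half x\cdot\nabla|\nabla u|^2=-|\nabla u|^2$ on $\partial B$. Hence \eqref{eq.green} and \eqref{eq.boch} yield Reilly's formula
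\[
\int(Lu)^2d\mu=\int\Gamma(u)\,d\mu+\int|\nabla u|^2d\sigma .
\]
Both $\int(Lu)^2d\mu$ and $-\int\nabla G\cdot\nabla u\,d\mu$ equal $\Var_\mu G$, so
\[
\Var_\mu G=-2\int\nabla G\cdot\nabla u\,d\mu-\int\Gamma(u)\,d\mu-\int|\nabla u|^2d\sigma,\qquad \nabla G=\nabla^2V\xi+A\nabla V .
\]
Insert this into \eqref{eq.raw}, and apply \eqref{eq.div} to the fields $A\nabla u$ and $A^2x$. With $h=\nabla u+Ax$, whose Jacobian is $Dh=\nabla^2u+A$, the result is
\begin{equation}\label{eq.key}
-(\log N)''(0)=\int\nabla^2V(\xi+\nabla u,\xi+\nabla u)\,d\mu+\int\frob{Dh}^2d\mu+\int\bigl(2|\nabla u|^2-|h|^2\bigr)d\sigma .
\end{equation}

(i) If $A=0$, then $h=\nabla u$ and all three terms are nonnegative. If the last two vanish, then $\nabla u\equiv0$, and the first is positive.

(ii) Let $y\in\R^d$ be a unit eigenvector of $C$ for the eigenvalue $\|C\|$. The function $y\cdot x'$ has $\sigma$-mean zero, so Lemma~\ref{lem.trace} gives $\|C\|^2\le\|C\|$. Thus $\|C\|\le1$.

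Since $\int Ax\,d\sigma=0$, the fields $h$ and $\nabla u$ have the same $\sigma$-average $c$. Put $p=h-c$ and $r=\nabla u-c$, so that $p-r=Ax$. Then
\[
\int\bigl(2|\nabla u|^2-|h|^2\bigr)d\sigma=\int\bigl(2|r|^2-|p|^2\bigr)d\sigma+|c|^2\sigma(\partial B).
\]
By uniqueness in the Neumann problem, $u$ is even in $x''$. Hence so is $p_i$ for $i\le d$. For these $i$ we have $\int p_ix''d\sigma=0$, and Cauchy--Schwarz gives $|\int p_ix\,d\sigma|^2\le\|C\|\int p_i^2d\sigma$. Apply Lemma~\ref{lem.trace} to every component of $p$, and discard its nonnegative second term when $i>d$. With $\beta=\half(1-\|C\|)\in[0,\half]$ we get
\[
\int\frob{Dh}^2d\mu\ge\int|p|^2d\sigma+\beta\int|p'|^2d\sigma .
\]
Identity \eqref{eq.key} now gives
\[
-(\log N)''(0)\ge\int\bigl(\beta|p'|^2+2|r|^2\bigr)d\sigma\ge\frac\beta2\int|p'-r'|^2d\sigma=\frac\beta2\tr(A^2C).\qedhere
\]
\end{proof}

\subsection{General log-concave densities}
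We can now prove the main result of this section.

\begin{theorem}\label{thm.concave}
For every log-concave density $f$ and every integer $\ell\ge0$, the function $\Phi$ is g-concave:
\[
\Phi(S_0\#_tS_1)\ge(1-t)\Phi(S_0)+t\Phi(S_1),\qquad S_0,S_1\in\pp_d,\quad t\in[0,1].
\]
\end{theorem}
\begin{proof}
Let $f_j$ be the convolution of $f$ with the Gaussian density of covariance $I/j$, multiplied by $e^{-|x|^2/j}$. Then $-\log f_j$ is smooth with positive definite Hessian, $f_j\le\|f\|_\infty$, and $f_j\to f$ in $L^1$. Also $f_j(x_j)\to f(x)$ whenever $x_j\to x\notin\partial K$. Define $m_j$ and $\Phi_j$ from $f_j$. Since $|m_j-m|\le\|f_j-f\|_1$ everywhere, $\Phi_j\to\Phi$ pointwise.

Write $S_t=S_0\#_tS_1=R_tR_t^T$, where $R_t=S_0^{1/2}e^{tA}$ and $A=\half\log(S_0^{-1/2}S_1S_0^{-1/2})$. By Proposition~\ref{prop.second}(i), the smooth function $\log m_j(\cdot,S_t)$ has negative definite Hessian. So it has a unique maximiser $z_j(t)$, which is smooth in $t$ by the implicit function theorem.

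Let $\phi_j(t)=\Phi_j(S_t)$, and let $C_j(t)$ be the matrix \eqref{eq.bC} for the data $f_j$, $z_j(t)$, $R_t$. The gradient in $z$ vanishes at $z_j(t)$. Hence $b=0$ there, and $z_j''(t)$ does not contribute to $\phi_j''(t)$. Thus $\phi_j''(t)=(\log N)''(0)$ with $a=R_t^{-1}z_j'(t)$, and \eqref{eq.modulus} gives
\begin{equation}\label{eq.phij}
\phi_j''(t)\le-\tfrac14\bigl(1-\|C_j(t)\|\bigr)\tr\bigl(A^2C_j(t)\bigr)\le0 .
\end{equation}
Concavity passes to the pointwise limit.
\end{proof}

\begin{remark}
The maximisation over $z$ cannot be omitted. Let $d=1$, $\ell=0$, and $f\propto e^x$ on $[-1,1]$. For $s<0$ we have $m(0,e^{2s})\propto\sinh(e^s)$, whose logarithm is strictly convex in $s$.
\end{remark}

\section{Recognising optimal ellipsoids}\label{sec.opt}
Call an ellipsoid \emph{optimal} if it maximises $m$ among all ellipsoids of the same volume $v$, and write $M(v)$ for the maximum. Optimal ellipsoids exist. Indeed, a sequence of ellipsoids of fixed volume that leaves every compact set of parameters has a subsequence that either lies in slabs of vanishing width or escapes to infinity. In both cases $m\to0$ along it.

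Let $T=\{f=\|f\|_\infty\}$, a compact convex set. Let $v_0$ be the volume of the largest ellipsoid in $T$, with $v_0=0$ if $T$ has empty interior. Let $c_\ell$ be the average of $(1-|x|^2)^{\ell/2}$ over the unit ball of $\R^d$. For an ellipsoid $E=E(z,S)$ of volume $v$,
\begin{equation}\label{eq.flat}
m(z,S)\le c_\ell\|f\|_\infty v,\qquad\text{with equality if and only if }E\subset T .
\end{equation}

\subsection{First-order conditions}
We begin with dilations, which are geodesics of $\pp_d$.

\begin{lemma}\label{lem.dil}
Let $S\in\pp_d$, $v=\vol E(0,S)$, and $g(s)=\Phi(e^{2s}S)$. The one-sided derivatives of $g$ lie in $[0,d]$. If $g(0)<0$, then $g'(0+)>0$. If $g(0)<\log(c_\ell\|f\|_\infty v)$, then $g'(0-)<d$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm.concave}, $g$ is concave on $\R$. As $s\to\infty$ we have $g(s)\to0$. As $s\to-\infty$ we have $g(s)-ds\to\log(c_\ell\|f\|_\infty v)$: the upper bound is \eqref{eq.flat}, and the lower bound follows by centring at interior points of $K$ where $f$ is close to $\|f\|_\infty$. All the assertions follow from concavity and these two limits.
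\end{proof}

The function $m$ can fail to be differentiable when the boundary of the ellipsoid overlaps $\partial K$. The next definition excludes this.

\begin{defn}[Regular ellipsoid]
An ellipsoid $E(z,RR^T)$ of positive mass is \emph{regular} if $z+Rx'\notin\partial K$ for almost every $x\in\partial B$.
\end{defn}

\begin{lemma}\label{lem.reg}
Among the ellipsoids of positive mass and given volume, all but countably many are regular. If $\ell\ge1$, all are regular. At a regular ellipsoid,
\begin{equation}\label{eq.first}
(\log N)'(0)=a\cdot b+\tr AC .
\end{equation}
If in addition $b=0$, then $\Phi(S)=\log m(z,S)$, and $s\mapsto\Phi(Re^{2sA}R^T)$ has derivative $\tr AC$ at $s=0$.
\end{lemma}
\begin{proof}
For $\ell\ge1$, the projection of surface measure on $\partial B$ to $\R^d$ is absolutely continuous, while $\partial K$ is Lebesgue null. For $\ell=0$ and $d\ge2$, the boundaries of distinct ellipsoids meet in a set of zero area, and $\partial K$ has $\sigma$-finite area. So only countably many of them meet $\partial K$ in positive area. For $\ell=0$ and $d=1$, at most four intervals of a given length have an endpoint in $\partial K$.

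The body $sa+e^{sA}B$ has radial function $1+s(a+A\theta)\cdot\theta+O(s^2)$ for $\theta\in\partial B$. At a regular ellipsoid, $F$ is bounded and continuous at almost every $\theta$. Polar coordinates and dominated convergence give \eqref{eq.first}.

If $b=0$, then $z$ maximises the log-concave function $m(\cdot,S)$. The concave function $s\mapsto\Phi(Re^{2sA}R^T)$ therefore lies above $\log m(z,Re^{2sA}R^T)$ and touches it at $s=0$. A concave function touched from below by a function differentiable at that point has the same derivative there.
\end{proof}

\begin{theorem}\label{thm.stat}
A regular ellipsoid is optimal if and only if $b=0$ and $C$ is a multiple of the identity.
\end{theorem}
\begin{proof}
The volume in \eqref{eq.lift} is constant when $\tr A=0$, so necessity follows from \eqref{eq.first}. Conversely, Lemma~\ref{lem.reg} shows that $z$ is an optimal centre for $S$, and that $\Phi$ has zero derivative at $S$ along each geodesic with $\tr A=0$. These geodesics reach every matrix with the same determinant as $S$. Now apply Theorem~\ref{thm.concave}.
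\end{proof}

\subsection{Uniqueness}
We need the equality case of the Pr\'ekopa--Leindler inequality, due to Dubuc~\cite{Dub}, in the following form. Let $0<t<1$, and let $F_0,F_1,F_t$ be log-concave functions on $\R^n$ with equal, finite, positive integrals. Suppose that $F_t((1-t)x+ty)\ge F_0(x)^{1-t}F_1(y)^t$ for all $x,y$. Then for some $c\in\R^n$ we have $F_1=F_0(\cdot-c)$ and $F_t=F_0(\cdot-tc)$ almost everywhere.

\begin{theorem}\label{thm.unique}
Let $v>0$ and $M(v)<1$. The optimal ellipsoid of volume $v$ is unique if and only if $v\ge v_0$.
\end{theorem}
\begin{proof}
If $v\le v_0$, then by \eqref{eq.flat} the optimal ellipsoids are those of volume $v$ inside $T$. There are infinitely many when $v<v_0$, and exactly one when $v=v_0$ by John's theorem~\cite{Bal}. From now on let $v>v_0$, so that $M(v)<c_\ell\|f\|_\infty v$.

\emph{Step 1: at a regular optimal ellipsoid, $C=\kappa I$ with $0<\kappa<1$.} Theorem~\ref{thm.stat} gives $b=0$ and $C=\kappa I$. By Lemma~\ref{lem.reg}, the function $g$ of Lemma~\ref{lem.dil} has $g'(0)=d\kappa$. Since $g(0)=\log M(v)$, that lemma gives $0<d\kappa<d$.

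\emph{Step 2: the matrix is unique.} Suppose that two optimal ellipsoids have matrices $S_0\ne S_1$. We use the notation from the proof of Theorem~\ref{thm.concave}, in which now $A\ne0$. The determinant is constant along $S_t$, so concavity gives $\Phi(S_t)=\log M(v)$ on $[0,1]$.

By Lemma~\ref{lem.reg}, for all but countably many $t$, every ellipsoid of positive mass with matrix $S_t$ is regular. Fix such a $t$. Since $m_j\to m$ uniformly, the sequence $z_j(t)$ is bounded, and each of its limit points is the centre of a regular optimal ellipsoid. Along a subsequence on which $z_j(t)$ converges, dominated convergence and Step~1 give $C_j(t)\to\kappa I$ for some $\kappa\in(0,1)$. Every subsequence contains one of this kind, so \eqref{eq.phij} yields
\[
\liminf_{j\to\infty}\bigl(-\phi_j''(t)\bigr)>0\qquad\text{for almost every }t\in(0,1).
\]
By Fatou's lemma, $\liminf_j\bigl[\phi_j'(\tfrac13)-\phi_j'(\tfrac23)\bigr]>0$. However, the concave functions $\phi_j$ converge to a constant on $[0,1]$, so their derivatives at interior points tend to zero. This is a contradiction.

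\emph{Step 3: the centre is unique.} Suppose that $E(z,S)$ and $E(z+Ra,S)$ are both optimal, with $a\ne0$. Let $F_t$ be the product of $F$ and the indicator of $ta+B$. By log-concavity of $m(\cdot,S)$, all the ellipsoids $E(z+tRa,S)$ with $t\in[0,1]$ are optimal, so the $F_t$ have equal integrals. Dubuc's theorem gives $F_t=F_0(\cdot-tc)$ almost everywhere. The vector $c$ is the difference of the barycentres of $F_1$ and $F_0$, so it does not depend on $t$.

Choose $t\in(0,1)$ for which the ellipsoid is regular, and let $\kappa$ be given by Step~1. Since $\kappa>0$, the sphere $ta+\partial B$ contains a point near which $F$ is positive. For $s$ close to $t$, compare the zero sets of the two sides of $F_s=F_t(\cdot-(s-t)c)$ near that point. The unit balls centred at $sa$ and at $ta+(s-t)c$ agree there, so they coincide, and $c=a$.

Consequently $F(x+(s-t)a)=F(x)$ for almost every $x\in ta+B$ and each $s\in[0,1]$. Up to a null set, $F$ is therefore constant on the chords of $ta+B$ parallel to $a$. Let $A=aa^T/|a|^2$. For $\tau<0$, the body $ta+e^{\tau A}B$ is obtained by shortening each such chord by the factor $e^\tau$, and this multiplies the integral of $F$ by $e^\tau$. By \eqref{eq.first}, $\kappa=\tr AC=1$, which contradicts Step~1.
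\end{proof}

\begin{corr}[Maximal intersection ellipsoids]\label{cor.body}
Let $K\subset\R^d$ be a convex body, and let $v$ lie between the volumes of its John and L\"owner ellipsoids, endpoints included. Then exactly one ellipsoid $E$ of volume $v$ maximises $\vol(K\cap E)$.
\end{corr}
\begin{proof}
Take $\ell=0$ and let $f$ be uniform on $K$. Below the L\"owner volume we have $M(v)<1$, and Theorem~\ref{thm.unique} applies. At the L\"owner volume the statement is the classical uniqueness of that ellipsoid.
\end{proof}

Theorem~\ref{thm.stat} also shows that the isotropy conditions of~\cite{AK,AP} are sufficient. Suppose that $\partial K\cap\partial B$ has zero area, and that surface measure on $K\cap\partial B$ is nonzero, centred and isotropic. Then $B$ maximises the intersection with $K$ among ellipsoids of its volume.

\section{Application to robust location and scatter}\label{sec.app}
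Fix a level $\gamma\in(0,1)$, and put $\gamma_0=\|f\|_\infty v_0$. This is the mass of the largest ellipsoid on which $f$ equals its maximum. It is zero whenever $\{f=\|f\|_\infty\}$ has empty interior.

\subsection{The MVE and S-functionals}
The S-functional with loss $1-(1-Q)_+^{\ell/2}$ is the solution of
\begin{equation}\label{eq.S}
\min_{z,\;S\succ0}\ \det S\qquad\text{subject to}\qquad m(z,S)\ge\gamma .
\end{equation}
For $\ell=0$, where the loss is read as the indicator of $\{Q>1\}$, this is the MVE. For $\ell=6$ it is the biweight S-functional.

\begin{theorem}\label{thm.mve}
For every log-concave density and every integer $\ell\ge0$, problem \eqref{eq.S} has a solution. It is unique if and only if $\gamma\ge c_\ell\gamma_0$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem.dil} gives $M(v)\le M(v')\le(v'/v)M(v)$ for $v<v'$, and the first inequality is strict when $M(v)<1$. Also $M(v)\to0$ as $v\to0$, and $M(v)\to1$ as $v\to\infty$. So there is exactly one $v$ with $M(v)=\gamma$, and the solutions of \eqref{eq.S} are the optimal ellipsoids of that volume. By \eqref{eq.flat}, $M(w)=c_\ell\|f\|_\infty w$ for $0<w\le v_0$. Hence $v\ge v_0$ if and only if $\gamma\ge c_\ell\gamma_0$. Now apply Theorem~\ref{thm.unique}.
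\end{proof}

\begin{example}
Products of exponential laws and multivariate skew-normal laws have $\gamma_0=0$, so the functionals \eqref{eq.S} are unique at every level. For the uniform law on a triangle, $\gamma_0=\pi/(3\sqrt3)>\half$, and the MVE at level $\half$ is not unique. For a tetrahedron, $\gamma_0=\pi/(6\sqrt3)<\half$, and it is unique.
\end{example}

\subsection{The MCD and its fixed-point iteration}
For a Borel set $D$ of positive mass, let $\theta(D)=(z_D,\Sigma_D)$ be the mean and covariance of $P$ conditioned on $D$. The MCD functional is the solution of
\begin{equation}\label{eq.mcd}
\min_D\ \det\Sigma_D\qquad\text{subject to}\qquad P(D)=\gamma .
\end{equation}

For $\theta\in\R^d\times\pp_d$, the function $r\mapsto P(Q_\theta\le r)$ is continuous. Since $K$ is convex, it is strictly increasing wherever its value lies in $(0,1)$. So there is exactly one ellipsoid $E_\theta=\{Q_\theta\le r\}$ of mass $\gamma$, and it depends continuously on $\theta$. The \emph{concentration step} of Rousseeuw and Van Driessen~\cite{RvD} is the continuous map
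\[
\Gc(\theta)=\theta(E_\theta).
\]
They showed that the step does not increase the determinant, and we repeat that argument below. The new point is that $\Gc$ has only one fixed point.

\begin{theorem}\label{thm.mcd}
Let $f$ be log-concave and $\gamma\ge\gamma_0$. Then $\Gc$ has exactly one fixed point $\theta^*$, and the iteration $\theta_{k+1}=\Gc(\theta_k)$ converges to $\theta^*$ from every $\theta_0$. Up to $P$-null sets, $E_{\theta^*}$ is the only solution of \eqref{eq.mcd}.
\end{theorem}
\begin{proof}
\emph{There is at most one fixed point.} Take $\ell=2$. Surface measure on $\partial B$ then projects to a multiple of Lebesgue measure on the unit ball of $\R^d$. So the conditions $b=0$ and $C\propto I$ say that $z$ is the conditional mean on $E(z,S)$ and that $S$ is proportional to the conditional covariance. By Theorem~\ref{thm.stat}, the ellipsoid $E_\theta$ of any fixed point $\theta$ is optimal for $\ell=2$.

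Consider two fixed points. Write their ellipsoids as $\{Q_i\le r_i\}$, $i=1,2$, where the quadratic forms $Q_i$ have matrices of determinant one. Let $H_i(r)=\int(r-Q_i)_+f\,dx$. Then $H_i(r)/r$ is the value of $m$ at the ellipsoid $\{Q_i\le r\}$, whose volume depends only on $r$. Optimality gives $H_1(r_1)\ge H_2(r_1)$ and $H_2(r_2)\ge H_1(r_2)$. Since $H_i'(r)=P(Q_i\le r)$, the assumption $r_1<r_2$ would imply
\[
\gamma(r_2-r_1)<H_1(r_2)-H_1(r_1)\le H_2(r_2)-H_2(r_1)\le\gamma(r_2-r_1),
\]
which is impossible. By symmetry, the two ellipsoids have the same volume $v$.

Their mass satisfies $\|f\|_\infty v\ge\gamma\ge\gamma_0$, so $v\ge v_0$. Also $M(v)<1$, because $\ell=2$. By Theorem~\ref{thm.unique} the two ellipsoids coincide, and hence so do the fixed points.

\emph{The determinant decreases.} Let $P(D)=\gamma$, $\theta=\theta(D)$ and $E=E_\theta$. Among sets of mass $\gamma$, the sublevel set $E$ minimises the integral of $Q_\theta$, uniquely up to $P$-null sets. With the arithmetic--geometric mean inequality this gives
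\begin{equation}\label{eq.descent}
d\Bigl(\frac{\det\Sigma_E}{\det\Sigma_D}\Bigr)^{1/d}\le\tr(\Sigma_D^{-1}\Sigma_E)\le\frac1\gamma\int_EQ_\theta\,dP\le\frac1\gamma\int_DQ_\theta\,dP=d .
\end{equation}
Thus $\det\Sigma_E\le\det\Sigma_D$. Equality forces $D=E$ up to a $P$-null set, and then $\Gc(\theta)=\theta$.

\emph{The iteration converges.} The pairs $\theta(D)$ with $P(D)\ge\gamma/2$ lie in a compact subset of $\R^d\times\pp_d$. Indeed, their second moments are bounded above, and their variances are bounded below because thin slabs have small mass. So the sequence $(\theta_k)_{k\ge1}$ is relatively compact, and its determinants decrease to a limit.

Let $\bar\theta$ be a limit point. Passing to a subsequence of the preceding iterates shows that $\bar\theta=\Gc(\theta')$ for some $\theta'$. Thus $\bar\theta=\theta(D)$ for a set $D$ of mass $\gamma$. By continuity, $\bar\theta$ and $\Gc(\bar\theta)$ have the same determinant, so $\bar\theta$ is a fixed point by \eqref{eq.descent}. Hence $\theta^*$ exists and $\theta_k\to\theta^*$.

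Finally, start the iteration at $\theta(D)$ for any feasible $D$. This shows that $\det\Sigma_D$ is at least the determinant at $\theta^*$. If they are equal, then equality holds in \eqref{eq.descent}, so $\theta(D)=\theta^*$ and $D=E_{\theta^*}$ up to a $P$-null set.
\end{proof}

\begin{remark}
The condition $\gamma\ge\gamma_0$ is necessary. If $\gamma<\gamma_0$, infinitely many ellipsoids of mass $\gamma$ lie in $T$. Each gives a fixed point, and their covariances have equal determinants. The proof shows that the ellipsoid of every other fixed point has the same volume, so it also lies in $T$. By the descent argument, all of them solve \eqref{eq.mcd}.
\end{remark}

\subsection{Finite samples}
Let $X_1,X_2,\ldots$ be independent with law $P$, and let $h_k$ be integers with $h_k/k\to\gamma$. For $J\subset\{1,\ldots,k\}$, let $\hat\theta_J$ be the sample mean and covariance of $(X_i)_{i\in J}$. Call $J$ \emph{stable} if $|J|=h_k$, its covariance is nonsingular, and $J$ indexes $h_k$ smallest values among $Q_{\hat\theta_J}(X_1),\ldots,Q_{\hat\theta_J}(X_k)$. The subset that defines the sample MCD is stable, and so is any subset at which the sample concentration steps stop~\cite{RvD}.

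\begin{corr}
Let $f$ be log-concave and $\gamma\ge\gamma_0$. Almost surely, $\hat\theta_{J_k}\to\theta^*$ for every sequence of stable subsets $J_k\subset\{1,\ldots,k\}$.
\end{corr}
\begin{proof}
Open and closed ellipsoids form a Vapnik--Chervonenkis class. Almost surely, therefore, the empirical integrals of each monomial of degree at most two converge uniformly over this class~\cite{VW}. We work on this event.

A stable $J_k$ contains all sample points in the interior of an ellipsoid $E_k=\{Q_{\hat\theta_{J_k}}\le r_k\}$ and none outside $E_k$. Boundaries of ellipsoids are $P$-null, so $P(E_k)\to\gamma$ and $\hat\theta_{J_k}-\theta(E_k)\to0$. By the compactness noted above, every subsequence has a further subsequence along which $\hat\theta_{J_k}$ tends to some $\theta\in\R^d\times\pp_d$. Along it $E_k\to E_\theta$, so $\theta=\Gc(\theta)$. Theorem~\ref{thm.mcd} gives $\theta=\theta^*$.
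\end{proof}

Thus, under a log-concave law with $\gamma\ge\gamma_0$, the concentration algorithm is consistent however it is started, even though it may miss the exact sample optimum.

\section{Conclusion}
The logarithm of the best mass of a translated ellipsoid is g-concave for every log-concave distribution. This gives uniqueness of maximal intersection ellipsoids for all convex bodies. It also gives the exact uniqueness threshold for the MVE, MCD and biweight S-functionals, and global convergence of the concentration iteration. The main analytic tool is a trace inequality on the ball that holds for every log-concave weight.

Our proof covers the kernels $(1-Q)_+^{\ell/2}$ with integer $\ell$. We do not know whether Theorem~\ref{thm.concave} holds for every radial log-concave kernel, as it does for even densities~\cite{CR}. We have also not proved a rate for the concentration iteration; the explicit bound \eqref{eq.modulus} may help in finding one.

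\end{document}
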